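# THE MINIMAX RISK OF $k$-MEANS, SUBSET SELECTION AND PERSISTENCE IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

Let $X$ be a random vector in the unit ball of $\mathbb R^d$. From $n$ observations we wish to select $k$ centers whose expected squared distance to $X$ is nearly minimal. This is the $k$-means, or empirical quantizer design, problem.

We show that the minimax excess risk is of order $k^{-2/d}\min\{1,\sqrt{k\min(d,\log k)/n}\}$, with universal constants, for all $n$, $d$ and $k\ge2$. This closes the gap left by Bartlett, Linder and Lugosi in 1998. Their lower bound turns out to be sharp in every fixed dimension, and not sharp in high dimensions. When $d\ge\log k$, a persistent procedure exists if and only if $k=o(n/\log n)$.

The upper bounds use approximation and entropy, as does Greenshtein's approach to best subset selection. For the lower bound we realize a subset selection problem inside $k$-means, using algebraic function fields.

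**1. Introduction and preliminaries.** Let $X_1,\ldots,X_n$ be i.i.d. with an unknown distribution $F$ on the unit ball $B$ of $\mathbb R^d$. We allow $d=\infty$, meaning a separable Hilbert space. A *codebook* is a finite nonempty set $\beta$ of points, and its risk is

$$L_F(\beta)=E_F\,h_\beta(X)^2,\qquad h_\beta(x)=\min_{b\in\beta}|x-b|.$$

Let $L_k^*=L_k^*(F)$ be the infimum of the risk over codebooks with at most $k$ points.

In signal compression $d$ is often small and $k$ large. In clustering of images or documents, and in kernel methods, $d$ may be far larger than $n$. We have two goals. The first is to find the price of not knowing $F$ in all these regimes. The second is to show that in high dimensions this price is governed by the same entropy as best subset selection.

DEFINITION 1. The minimax excess risk is

$$\mathcal E(n,k,d)=\inf_{\hat\beta}\sup_F\,\big[E L_F(\hat\beta)-L_k^*(F)\big],$$

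where $\hat\beta$ ranges over all procedures, possibly randomized, that select at most $k$ points.

Throughout, $c$ and $C$ are positive universal constants that may change from line to line, and

$$r=k^{-1/d}.$$

THEOREM 1. *For all $n\ge1$, $k\ge2$ and $1\le d\le\infty$,*

$$(1)\qquad c\le \frac{\mathcal E(n,k,d)}{k^{-2/d}\min\Big\{1,\sqrt{k\min(d,\log k)/n}\Big\}}\le C.$$

Theorem 1 is the combination of Theorems 2, 3 and 4 below; note that $e^{-1}\le r\le1$ when $d\ge\log k$.

As in [13], consider a triangular array with $k=k_n$ and $d=d_n$. Call a procedure *persistent* if its excess risk tends to zero in probability, uniformly in $F$. Centers may be projected onto $B$, so the loss is bounded, and we obtain the following.

COROLLARY 1. *If $d_n\ge\log k_n$, a persistent procedure exists if and only if $k_n=o(n/\log n)$.*

*Earlier work.* Bartlett, Linder and Lugosi [5] proved, in our normalization and for $n$ large enough, that

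$$c\sqrt{k^{1-4/d}/n}\ \le\ \mathcal E(n,k,d)\ \le\ C\sqrt{k^{1-2/d}\,d\log n/n}.$$

Antos [1] improved the constant in the lower bound and included $k=2$. Biau, Devroye and Lugosi [6] gave the dimension-free bound $Ck/\sqrt n$. Fefferman, Mitter and Narayanan [9] and Appert and Catoni [2] obtained $\sqrt{k/n}$ times logarithmic factors in $n$ and $k$. Cohen-Addad, Lattanzi and Schwiegelshohn [7] obtained $C\sqrt{k\log k/n}$.

Thus the best bounds known to us left a factor polynomial in $k$ in fixed dimension, and a factor $\sqrt{\log k}$ in high dimensions. Theorem 2 closes the first gap by a new upper bound. Theorem 4 closes the second by a new lower bound; in particular, the rate $\sqrt{k/n}$ is not attainable. The rate in Theorem 3 is that of [7]. We give a separate proof so that (1) is self-contained.

*Discussion of the relation to subset selection.* Greenshtein [13] explains persistence in two steps. First, there are only $\exp(O(k\log m))$ ways to choose $k$ variables out of $m$. Second, by Maurey's lemma [17], a predictor under an $l_1$ constraint is close to an average of a few random atoms, so it may be counted in the same way. The resulting condition is $k=o(n/\log n)$.

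In Section 2 a similar count arises for subsets of grids. In Section 3 we use an analog of the second step with Gaussian atoms. In Section 4 we show that the count cannot be improved. We construct distributions whose optimal codebooks are selected from polynomially many equally good candidates, and for which the selection matters.

**2. Subsets of a grid and low dimensions.** Here $d<\infty$. We use the fact that, for $0<u\le3$, the ball $B$ contains a $u$-net of at most $(3/u)^d$ points.

THEOREM 2. $\mathcal E(n,k,d)\le Cr^2\min\{1,\sqrt{kd/n}\}$.

The following lemma says that an optimal codebook is also good for the cubic loss. Asymptotic results of this type, for a fixed $F$, are in [12].

LEMMA 1. (a) *For $j\ge2$, $L^*_{j-1}-L^*_j\le128\,j^{-1-2/d}$.*

(b) *If $k/2\le j\le k$ and $\beta\subset B$ is an optimal codebook of size $j$, then $E_Fh_\beta^3\le Cr^3$.*

PROOF. (a) Take an optimal codebook of size $j$. We may assume that all its cells have positive mass, so each center is the mean of its cell. More than $j/2$ cells have mass at most $2/j$. By comparing volumes, two of their centers are within $4(2/j)^{1/d}\le8j^{-1/d}$ of each other. Assigning one of these cells to the other center costs at most $(2/j)\cdot64j^{-2/d}$.

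(b) By (a), adding a point to $\beta$ lowers the risk by at most $f=Cr^2/k$. For $\rho=6r2^i\le2$, $i\ge0$, let $A_\rho=\{x\in B:\rho\le h_\beta(x)<2\rho\}$. Choose in $A_\rho$ a maximal $\rho/2$-separated set, of size $N_\rho$.

Adding one of these points lowers the loss by at least $3\rho^2/4$ on the part of $A_\rho$ within $\rho/2$ of it. Hence $F(A_\rho)\le4fN_\rho/(3\rho^2)$.

For a given $\rho$, the open balls of radius $\rho/4$ around the chosen points are disjoint. They lie in $\frac32B$, and $3\rho/4\le h_\beta\le9\rho/4$ on them. So a point is covered for at most two values of $\rho$, and $\sum_\rho N_\rho\rho^d\le2\cdot6^d$. Therefore

$$E_Fh_\beta^3\le(6r)^3+11f\sum_\rho\rho N_\rho\le(6r)^3+22f\,6^d(6r)^{1-d}\le Cr^3.\qquad\square$$

PROOF OF THEOREM 2. A $3r$-net with at most $k$ points has risk at most $9r^2$. We may thus assume $\gamma=\sqrt{kd/n}\le1/2$. Put $\lambda=\gamma/r$. Let $\mathcal B$ be the class of codebooks $\beta\subset B$ with at most $k$ points and $h_\beta\le6/\lambda$ on $B$. Select

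$$\hat\beta=\arg\min_{\beta\in\mathcal B}\frac1n\sum_i\big[h_\beta(X_i)^2+\lambda h_\beta(X_i)^3\big].$$

We compare it with a codebook $\beta^0\in\mathcal B$. If $\lambda\le3$, let $\beta^0$ be optimal. Otherwise take a $3/\lambda$-net of at most $\lambda^d\le\gamma k$ points, and add an optimal codebook of the remaining size. By Lemma 1,

$$E_F[h_{\beta^0}^2+\lambda h_{\beta^0}^3]\le L_k^*+C\gamma r^2.$$

Let $G(h)=h^2+\lambda h^3/2$, and note that $0\le G'(h)\le11h$ on $[0,6/\lambda]$. We symmetrize with an offset, as in [16], using the identity

$$\tilde h^2-h^2-\lambda h^3=G(\tilde h)-G(h)-\tfrac\lambda2(\tilde h^3+h^3).$$

With independent random signs $\varepsilon_i$, this gives $EL_F(\hat\beta)\le L_k^*+C\gamma r^2+2ES$, where

$$S=\sup_{\beta\in\mathcal B}\frac1n\sum_i\Big[\varepsilon_iG(h_\beta(X_i))-\frac\lambda2h_\beta(X_i)^3\Big].$$

We fix the sample and show that $ES\le C\gamma r^2$.

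*The case $d\ge2$.* Let $u_j=3r2^{-j}$ for integers $j\ge j_0$, where $j_0\le0$ is chosen so that $1\le u_{j_0}\le3$. Round $\beta$ to a subset $\beta^j$ of a $u_j$-net with at most $k2^{jd}$ points. The number of possible subsets is at most $e^{H_j}$, where

$$H_j=k2^{jd}\quad(j\le0),\qquad H_j=2kdj\quad(j>0).$$

For $j>0$ we used the bound $(e2^{jd})^k$ on the number of subsets of size at most $k$. The sequence $H_j$ increases, and $H_j\ge1+j-j_0$.

Put $h=h_\beta$ and $h^j=(h_{\beta^j}-2u_j)_+$. Then $h^{j_0}=0$ and $h-3u_j\le h^j\le(h-u_j)_+$. Hence $G(h)=\sum_{j>j_0}\Delta_j$, where

$$\Delta_j=G(h^j)-G(h^{j-1}),\qquad|\Delta_j|\le66u_jh\,1\{h>u_j\}.$$

There are at most $e^{2H_j}$ possible functions $\Delta_j$. Let $\|\cdot\|$ be the empirical $L_2$ norm. By Hoeffding's inequality and a union bound, there is a random $Z$ with $EZ^2\le C$ such that, for all $j$ and $\beta$,

$$\frac1n\sum_i\varepsilon_i\Delta_j(X_i)\le Z\sqrt{H_j/n}\,\|\Delta_j\|.$$

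Let $m^3=n^{-1}\sum_ih(X_i)^3$. We have $\|\Delta_j\|\le66\sqrt{u_j}\,m^{3/2}$, which we use for $j\le0$, and $\|\Delta_j\|\le66u_jm$, which we use for $j>0$. Since $u_jH_j=3rk2^{j(d-1)}$ for $j\le0$, both series converge, and

$$S\le\sup_{m\ge0}\Big[CZ\gamma(\sqrt r\,m^{3/2}+rm)-\frac{\gamma m^3}{2r}\Big]\le C\gamma r^2(Z^2+Z^{3/2}).$$

*The case $d=1$.* Now $\gamma r^2=1/(n\lambda)$. Order the observations and split them, from left to right, into maximal blocks satisfying $l\sqrt N\le1/\lambda$. Here $N$ is the number of points in the block and $l$ is its length.

For one block, let $M$ be the largest absolute partial sum of its signs, so that $EM^3\le CN^{3/2}$. Let $m$ be the least value of $h_\beta$ at its points. Since $h_\beta$ is 1-Lipschitz, summation by parts bounds the contribution of the block to $nS$ by

$$CMl^2+\big(CMm^2-\lambda Nm^3/2\big).$$

The first term has mean at most $Cl/\lambda$. The second is at most $CM^3/(\lambda N)^2$, whose mean is at most $C/(\lambda^2\sqrt N)$. By maximality this is at most $Cl'/\lambda$, where $l'$ is the distance from the first point of the block to the first point of the next one.

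For the last block we use $m\le2$ instead, and bound the second term by $CM^2/(\lambda N)$, whose mean is at most $C/\lambda$. Since $\sum l\le2$ and $\sum l'\le2$, we obtain $nES\le C/\lambda$. $\square$

**3. Random averages and high dimensions.** When $d$ is large the grids are too rich, and we approximate the centers by random averages. Their entropy is measured by mutual information $I(\cdot\,;\cdot)$. Gaussian perturbations of the centers were used in [2], and chaining of mutual information is developed in [4].

THEOREM 3. *For every $d\le\infty$ and $k\ge2$, empirical risk minimization has expected excess risk at most $C\sqrt{k\log k/n}$.*

The next lemma allows us to pay only for the information that two independent approximations have in common.

LEMMA 2. *Let $T$ be a function of $\varepsilon$ with values in a Euclidean space. Let $A,A'$ be conditionally i.i.d. given $\var_{}\!\varepsilon$, with $I(A;A')\le R$ and $E\|A-T\|^2\le V$, where $R>0$. Then there is a random $W$ with*

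$$I(\varepsilon;W)\le7R,\qquad E\|W-T\|^2\le7V.$$

*The same holds when $T$ also depends on a variable $U$, and the independence and the informations are conditional on $U$.*

PROOF. If $V=0$, take $W=A$. Otherwise let $\theta=R/V$, let $\pi$ be the law of $A$, and put

$$\Psi_\theta(t)=-\log\int e^{-\theta\|t-w\|^2}d\pi(w)=\min_\mu\Big[KL(\mu\|\pi)+\theta\int\|t-w\|^2d\mu(w)\Big].$$

Taking for $\mu$ the law of $A'$ given $A$ shows that $E\Psi_{2\theta}(A)\le R+4\theta V$. Also $\Psi_\theta(T)\le\Psi_{2\theta}(A)+2\theta\|A-T\|^2$. Draw $W$ from the minimizing $\mu$ at $t=T$. Then

$$I(\varepsilon;W)+\theta E\|W-T\|^2\le R+6\theta V=7R.$$

For the conditional version, argue given $U$ with the same $\theta$, and average. $\square$

LEMMA 3. *Let $|x_i|\le1$ and $\phi_i(z)=\max_{j\le k}\langle x_i,z_j\rangle$, and write $|z|^2=\sum_j|z_j|^2$. Then*

$$E\sup_{|z|\le1}\frac1n\sum_i\varepsilon_i\phi_i(z)\le C\sqrt{\log k/n}.$$

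PROOF. Let $z=z(\varepsilon)$ be a maximizer with components in the span of the $x_i$. Put $T=(\phi_i(z))_i$ and $\|t\|^2=n^{-1}\sum t_i^2$. For $R=1,2,4,\ldots$ we will find $W_R$ such that

$$(2)\qquad I(\varepsilon;W_R)\le CR,\qquad\sum_R\big(R\,E\|W_R-T\|^2\big)^{1/2}\le C\sqrt{\log k}.$$

This suffices. For any random vector $\Delta$, apply the Donsker–Varadhan inequality to $\sum_i(\theta\varepsilon_i\Delta_i-\theta^2\Delta_i^2/2)$ and optimize in $\theta$. This gives

$$E\frac1n\sum_i\varepsilon_i\Delta_i\le\big(2I(\varepsilon;\Delta)E\|\Delta\|^2/n\big)^{1/2}.$$

Take the $W_R$ conditionally independent given $\varepsilon$, apply this bound to $W_1$ and to each $W_{2R}-W_R$, and sum.

*Splitting the spectrum.* Let $K$ be a power of two with $k\le K<2k$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $n^{-1}\sum x_ix_i^{\top}$, padded with zeros. Block $u\ge0$ consists of the eigendirections with index in $[K^u,K^{u+1})$. Let $a_u^2$ be the sum of its eigenvalues. Let $z^u$ be the corresponding part of $z$, of dimension $m_u=k(K^{u+1}-K^u)$, and put $b_u^2=E|z^u|^2$. Then $\sum a_u^2\le1$ and $\sum b_u^2\le1$.

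Fix $w\ge0$ and consider the levels $K^w\le R<K^{w+1}$. Form $U$ from the parts $z^u$, $u\le w-3$, by adding independent Gaussian noise of variance $b_u^2K^{-2(w-u)}/m_u$ to each coordinate. The capacity bound for Gaussian channels gives

$$I(\varepsilon;U)\le\sum_{u\le w-3}\frac{m_u}2\log(1+K^{2(w-u)})\le CK^w.$$

Let $\zeta$, $a^2$ and $b^2$ be the sums of $z^u$, $a_u^2$ and $b_u^2$, respectively, over $w-2\le u\le w$. Put $T'=(\phi_i(U+\zeta))_i$.

We have $|\phi_i(z)-\phi_i(z')|^2\le\sum_j\langle x_i,z_j-z_j'\rangle^2$. Also, the eigenvalues in block $u\ge1$ are at most $2a_{u-1}^2K^{-u}$. Hence

$$(3)\qquad(E\|T-T'\|^2)^{1/2}\le\sum_{u\le w-3}a_ub_uK^{u/2-w}+\sqrt2\sum_{u>w}a_{u-1}b_uK^{-u/2}.$$

Multiplied by $K^{(w+1)/2}$ and summed over $w$, the right-hand side is at most $C$. It remains to approximate $T'$. If $b=0$ we take $W_R=T'$, so assume $b>0$.

*Two averages.* Let $Y_\tau=\zeta+G/\sqrt\tau$, with $G$ standard Gaussian and independent of $(\varepsilon,U)$. For integer $\tau$ this is Maurey's average of $\tau$ atoms with law $N(\zeta,I)$. Let $Y_\tau'$ use an independent copy of $G$. Put

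$$i(\tau)=I(\zeta;Y_\tau|U)\le\tau b^2/2,\qquad\Gamma_\tau=I(Y_\tau;Y_\tau'|U).$$

The mean of $Y_\tau$ and $Y'_\tau$ is sufficient for $\zeta$, so $\Gamma_\tau=2i(\tau)-i(2\tau)$. With $\tau_0=K^w/b^2$, telescoping gives

$$(4)\qquad\sum_{\tau=\tau_0,2\tau_0,4\tau_0,\ldots}\Gamma_\tau/\tau\le b^2.$$

Next let $A_\tau=E(T'|Y_\tau,U)$ and $V(\tau)=E\|A_\tau-T'\|^2$. Fix a coordinate $i$. Let $x$ be the part of $x_i$ in the three middle blocks, and let $J$ be the first index attaining the maximum in $T_i'$. Put $M=E(\zeta|Y_\tau,U)$ and $M'=E(\zeta|Y_\tau,U,J)$.

If $J$ is known, $\langle x_i,(U+Y_\tau)_J\rangle$ estimates $T_i'$ with mean squared error $|x|^2/\tau$. The region on which $J$ is a maximizing index is convex, so $E(T_i'|Y_\tau,U,J)=\phi_i(U+M')$. This is within $|x||M'-M|$ of $\phi_i(U+M)$. Consequently,

$$E(A_{\tau,i}-T_i')^2\le|x|^2\big(1/\tau+E|M'-M|^2\big).$$

The derivative in $\tau$ of the mutual information in this channel is half the minimum mean squared error [14]. Applying this with and without conditioning on $J$,

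$$\int_0^tE|M'-M|^2d\tau=2I(J;Y_t|U)\le2\log k.$$

Since $V$ is nonincreasing, the set $\mathcal T=\{\tau_0,2\tau_0,4\tau_0,\ldots,K\tau_0\}$ satisfies

$$(5)\qquad\sum_{\tau\in\mathcal T}\tau V(\tau)\le2\int_{\tau_0/2}^{K\tau_0}V\le Ca^2\log k.$$

For each level $R$ under consideration, let $\tau(R)$ be the largest $\tau\in\mathcal T$ with $\Gamma_\tau\le R$. It exists because $\Gamma_{\tau_0}\le K^w$. Lemma 2 gives $W_R$ with $I(\varepsilon;W_R)\le CR$ and $E\|W_R-T'\|^2\le7V(\tau(R))$.

If $\tau(R)<K\tau_0$, then $R<\Gamma_{2\tau(R)}$. Otherwise $R<b^2\tau(R)$. Summing geometric series and using Cauchy–Schwarz, (4) and (5), we get

$$\sum_R\sqrt{RV(\tau(R))}\le4\Big(b^2+\sum_{\tau\in\mathcal T}\frac{\Gamma_{2\tau}}\tau\Big)^{1/2}\Big(\sum_{\tau\in\mathcal T}\tau V(\tau)\Big)^{1/2}\le Cab\sqrt{\log k}.$$

The sum of $ab$ over $w$ is at most 3. Together with (3), this proves (2). $\square$

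PROOF OF THEOREM 3. We may restrict to centers $\beta_j\in B$. Then

$$h_\beta(x)^2=|x|^2-\max_j\big\langle(x,1),(2\beta_j,-|\beta_j|^2)\big\rangle.$$

The vector $(x,1)$ has norm at most $\sqrt2$, and the parameter has norm at most $\sqrt{5k}$. The result follows from symmetrization and Lemma 3. $\square$

**4. Subset selection inside $k$-means.** The main result of this section is the following.

THEOREM 4. *For $k\ge2$, $\mathcal E(n,k,d)\ge cr^2\min\{1,\sqrt{k\min(d,\log k)/n}\}$.*

Since $\mathcal E$ is nondecreasing in $d$, we may assume $d<\infty$. To obtain a bound of order $n^{-1/2}$ for every $n$, we need many codebooks that are exactly optimal. We certify optimality by prices, as in the duality for facility location [15].

A *configuration* consists of finitely many atoms $p\in B$, masses $m_p>0$, prices $\alpha_p\in[0,1]$, a number $f>0$ and an integer $K$, such that

$$(6)\qquad\sum_pm_p(\alpha_p-|p-b|^2)_+\le f\qquad\text{for every point }b.$$

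Equivalently, every nonempty set $A$ of atoms, with weighted mean $\bar p_A$, has *gain* $\sum_{p\in A}m_p(\alpha_p-|p-\bar p_A|^2)$ at most $f$. By (6), every codebook satisfies

$$(7)\qquad\sum_pm_p\min\{h_\beta(p)^2,\alpha_p\}\ge\sum_pm_p\alpha_p-f|\beta|.$$

Call $\beta$ *tight* if $|\beta|\le K$ and $\sum m_ph_\beta(p)^2=\sum m_p\alpha_p-fK$.

CONDITION 1. There are $N$ distinguished *test atoms*, each of mass 1, and the total mass is at most $N/c_0$. Tight codebooks exist. For independent random signs $\sigma_p$ on the test atoms,

$$E\min_{\beta\text{ tight}}\sum_p\sigma_ph_\beta(p)^2\le-c_0N.$$

EXAMPLE 1. Take test atoms $-1,0,1$ on the line, with $\alpha_p=f=1/2$ and $K=2$. The codebooks $\{-1/2,1\}$ and $\{-1,1/2\}$ are tight. Their losses are $(1/4,1/4,0)$ and $(0,1/4,1/4)$. Condition 1 holds with $c_0=1/24$.

The next lemma is an Assouad-type argument. Separated copies of a small configuration are also used in [5].

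LEMMA 4. *If a configuration in $\mathbb R^d$ satisfies Condition 1 and $K\le k$, then*

$$\mathcal E(n,k,d)\ge c(c_0)\,r^2\min\{1,\sqrt{kN/(Kn)}\}.$$

PROOF. By comparing volumes, $\frac12B$ contains $k$ sites at mutual distances at least $r/2$. Measure lengths in units of $r/8$. Place copies of the configuration at $M=\lfloor k/K\rfloor$ sites. At each of $k-MK$ other sites, place one atom of mass $f$ and price 1.

The sites are at least 4 units apart, so (6) and (7) hold for the whole system. Let $v$ be the right-hand side of (7) with $|\beta|=k$. Since tight codebooks exist, $fK\le N/c_0$. Hence the total mass $W$ lies between $MN$ and $2MN/c_0$.

Change the mass of each test atom to $1+\gamma\sigma_p$, where $\gamma\le1/2$, and normalize to obtain $F_\sigma$. Changing one sign moves the vector $\sqrt{F_\sigma}$ by at most $4\gamma/\sqrt W$. It therefore changes the law of the sample by at most $4\gamma\sqrt{n/W}$ in total variation.

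The truncated losses in (7) lie in $[0,1]$. So, for any procedure, the unnormalized risk averaged over $\sigma$ is at least

$$v-4\gamma^2MN\sqrt{n/W}.$$

Choosing the best tight codebook in each copy, together with the single atoms, gives average unnormalized risk at most $v-\gamma c_0MN$. Take $\gamma=\min\{1/2,(c_0/8)\sqrt{W/n}\}$. The excess risk is nonnegative and the normalizing mass is at most $2W$, so

$$\mathcal E(n,k,d)\ge(r/8)^2\gamma c_0MN/(4W).$$

Since $M\ge k/(2K)$, the lemma follows. $\square$

We thus need about $\log K$ test atoms for each center.

LEMMA 5. *There are universal constants $c_0,c,C$ and an increasing geometric progression of integers $\nu$ with the following property. For each of its terms there is a configuration satisfying Condition 1, of dimension at most $C\nu$, with $K\le e^{C\nu}$ and $N/K\ge c\nu$.*

PROOF OF THEOREM 4. If $\min(d,\log k)$ is below a large constant, use Example 1 in Lemma 4. Otherwise use Lemma 5 with the largest $\nu$ such that $C\nu\le\min(d,\log k)$. $\square$

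For Lemma 5 we need a version of Rödl's nibble [18] with growing edge size. A hypergraph is *linear* if two edges share at most one vertex.

LEMMA 6. *Let $s\to\infty$. Consider an $s$-uniform, $D$-regular linear hypergraph on $N$ vertices, with $D\ge e^{6s}$ and $\log N=O(s)$. Retain each vertex independently with probability $1/2$. With probability $1-o(1)$, the retained vertices contain disjoint edges covering at least $N/150$ vertices.*

PROOF. Put $\theta=1/(10s)$ and, for $0\le i\le s$,

$$D_i=D2^{1-s}e^{-i\theta(s-1)},\qquad\eta_i=4^ie^{-2s}.$$

Then $\eta_i=o(1)$ and $\eta_i^2D_i\ge e^s$. By linearity, the degree of a retained vertex in the induced hypergraph is binomial with mean $D_0$. With probability $1-o(1)$, all these degrees are $(1\pm\eta_0)D_0$, and $N_0\ge N/3$ vertices are retained. Fix such an outcome.

Suppose that $N_i$ vertices remain, with degrees $(1\pm\eta_i)D_i$. Activate each remaining edge independently with probability $1-e^{-\theta/D_i}$. Delete the vertices of all activated edges, and select those activated edges that meet no other activated edge.

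Let $Z_v$ count the edges through $v$ that meet no activated edge avoiding $v$. If $v$ survives, this is its new degree. By linearity, each edge through $v$ meets $(1\pm2\eta_i)(s-1)D_i$ edges avoiding $v$. Hence $EZ_v=(1\pm3\eta_i)D_{i+1}$.

We use the following inequality (see [20]). A function of independent Bernoulli($p$) variables, with bounded differences $c_j\le s$, deviates from its mean by $t$ with probability at most $2\exp(-t^2/(2p\sum c_j^2+2st/3))$. At most $4sD_i^2$ edges affect $Z_v$, each by at most $s$. So all new degrees are $(1\pm\eta_{i+1})D_{i+1}$, except with probability $2N\exp(-ce^s/s^2)=o(\theta)$.

A vertex is deleted with probability at most $2\theta$. It is covered by a selected edge with probability at least $(1-o(1))\theta e^{-2\theta s}\ge\theta/2$. There is therefore an outcome with the required degrees in which

$$\#\text{covered}\ge\#\text{deleted}/8+\theta N_i/5.$$

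After $s$ rounds, at least $(N_0-N_s)/8+N_s/50\ge N_0/50$ vertices are covered. $\square$

PROOF OF LEMMA 5. The test atoms will be covered by "lines" of $s\asymp\nu$ atoms. One parallel class of lines is served by fixed, heavy atoms. All admissible lines are equally good clusters, and a tight codebook may select any disjoint family of them of a prescribed size.

*Step 1. Function fields.* Let $\ell$ be a sufficiently large fixed prime power, and put $q=\ell^2$. By Garcia and Stichtenoth [11], for each $g=\ell^i$ there is a function field $\mathcal F$ over $\mathbb F_q$, of genus less than $g$, with distinct rational places $P_\infty,P_1,\ldots,P_\nu$, where $\nu=(\ell-1)g$. We take $g$ large.

We use these standard facts [19], where $\mathcal L(G)$ is the Riemann–Roch space of a divisor $G$.

- Every divisor class has a representative whose support avoids $P_1,\ldots,P_\nu$. For such a $G$, a nonzero element of $\mathcal L(G)$ vanishes at no more than $\deg G$ of these places.
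- $\mathcal L(G-tP_\infty)$ has codimension at most $t$ in $\mathcal L(G)$.
- There are at most $(1+\ell)^{2g}$ divisor classes of each degree.
- $\mathcal L(2gP_\infty)$ has dimension greater than $g$, and evaluation at any two of $P_1,\ldots,P_\nu$ maps it onto $\mathbb F_q^2$.

*Step 2. Paired places.* Let $s=q^{j+1}$ be the largest power of $q$ not exceeding $\nu/40$, and put $\mu=\nu/q^j\ge40q$. Draw $x_1,\ldots,x_j$ independently and uniformly from $\mathcal L(2gP_\infty)$. Call $(x_1(P),\ldots,x_j(P))$ the *type* of $P$, and let $n_\omega$ count the places of type $\omega$.

The types are uniform and pairwise independent, so $E\sum_\omega|n_\omega-\mu|\le\nu/\sqrt\mu$. Fix an outcome for which this sum is at most $2\nu/\sqrt\mu$ and $1,x_1,\ldots,x_j$ are linearly independent. Their span $\mathcal X$ has $s$ elements. For uniform $x\in\mathcal X$, each $x(P)$ is uniform, and the values at two places of different types are independent.

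Among the places of type $\omega$, form $\lfloor\min(n_\omega,\mu)/2\rfloor$ disjoint pairs. The total number $w$ of pairs satisfies

$$\nu/2\ge w\ge\nu/2-\nu/\sqrt\mu-\nu/\mu\ge\nu/2-g.$$

*Step 3. Slopes.* The pigeonhole argument here follows the constructions of codes with many light words [3] and of locally dense codes [8].

A *transversal* $T$ contains one place from each pair. There are $2^w$ of them. Choose a divisor class containing the most transversals, and represent it by $G$ as in Step 1. For each $T$ in this class, choose $a_T\in\mathcal L(G)$ with divisor $T-G$. Keep only those $T$ for which $a_T$ lies in a most frequent coset of $\mathcal L(G-60gP_\infty)$. At least $2^w(1+\ell)^{-2g}q^{-60g}$ transversals remain. Fix one of them, $T_*$, and write $a_*=a_{T_*}$.

There are at most $\ell^{4g}$ sets of at most $4g$ places. So all but $\ell^{4g}$ of the remaining $T$ avoid some $4g$-element subset of $T_*$. We can therefore fix $R\subset T_*$, with $|R|=4g$, such that the family $\mathcal S$ of remaining transversals that avoid $R$ has size

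$$D\ge2^w(1+\ell)^{-2g}q^{-60g}\ell^{-4g}-1\ge2^{\nu/4}\ge e^{6s}.$$

The middle inequality holds because $\ell$ is large. Let $\Omega$ be the set of paired places not in $R$. Each $a_T$, $T\in\mathcal S$, has exactly $w$ zeros in $\Omega$, whereas $a_*$ has $w-4g$.

*Step 4. Lines.* Put $v(x)=(x,x^2)$ and $\mathcal Y=\mathcal L(G-56gP_\infty)^2$. The test atoms are indexed by the pairs

$$(x,y),\qquad x\in\mathcal X,\quad y\in\mathcal Y+a_*v(x).$$

Thus $N=s|\mathcal Y|$, and $|\mathcal Y|\le q^\nu$. For $a\in\mathcal F$ and $b\in\mathcal F^2$, the *line* $\Lambda(a,b)$ is the set of test atoms with $y=b+av(x)$.

The *home lines* $\Lambda(a_*,b)$, $b\in\mathcal Y$, partition the test atoms. The *admissible lines* are $\Lambda(a_T,b)$, with $T\in\mathcal S$ and $b\in\mathcal Y$. Each has $s$ atoms, since $(a_T-a_*)v(x)\in\mathcal Y$. They form a $D$-regular linear hypergraph.

Call two distinct test atoms *adjacent* if they lie on a common line. Three pairwise adjacent atoms lie on one line. Indeed, $v(x)-v(x')$ and $v(x')-v(x'')$ are linearly independent over $\mathcal F$ for distinct $x,x',x''$, and this forces the three slopes to be equal.

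Let $\operatorname{agr}(y,y')=\#\{P\in\Omega:y(P)=y'(P)\}$. For distinct test atoms we claim that

$$(8)\qquad\operatorname{agr}(y,y')\le\begin{cases}w+2g,&\text{if they are adjacent},\\ w-54g,&\text{otherwise.}\end{cases}$$

If $x=x'$, then $y-y'\in\mathcal Y\setminus\{0\}$ has at most $w-56g$ zeros. If $x\ne x'$, write

$$y-y'=(u_1,u_2)=(\eta_1,\eta_2)+a_*(x-x')(1,x+x'),\qquad(\eta_1,\eta_2)\in\mathcal Y.$$

The function $u_2-(x+x')u_1=\eta_2-(x+x')\eta_1$ lies in $\mathcal L(G-54gP_\infty)$, and it is nonzero unless the atoms are adjacent. This gives the second bound. For the first, $u_1$ lies in $\mathcal L(G+2gP_\infty)$. It is nonzero, because $a_*(x-x')$ is a nonzero function with at least $w$ zeros and so cannot equal $-\eta_1$.

*Step 5. The Euclidean embedding.* Let $H(y)\in\mathbb R^{\Omega\times\mathbb F_q^2}$ be the indicator vector of $\{(P,y(P)):P\in\Omega\}$. Then $\langle H(y),H(y')\rangle=\operatorname{agr}(y,y')$.

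We add a short correction that makes each home line a regular simplex. Let

$$Q(x,x')=\#\{P\in\Omega\setminus T_*:x(P)=x'(P)\}-w/q.$$

The set $\Omega\setminus T_*$ is a transversal, and $Q=(s/q)\sum_{P\in\Omega\setminus T_*}\Pi_P$, where $\Pi_P$ projects onto the mean-zero functions of $x(P)$. Projections of different types are orthogonal, and each type occurs at most $\mu/2$ times. Hence $Q\preceq\alpha I$, where $\alpha=\nu/2$. Choose $\xi_x\in\mathbb R^s$ with Gram matrix $\alpha I-Q$. Then $|\xi_x|^2=\nu/2-w+w/q\le2g$.

The test atom $(x,y)$ is placed at $(H(y),\xi_x,0)$. For each home line we add an *anchor* of mass $s$, placed at

$$\Big(\frac1s\sum_xH(b+a_*v(x)),\ 0,\ \sqrt{\alpha/s}\Big).$$

Put $\tau=w-4g+w/q$ and $\kappa(p,p')=\langle p,p'\rangle-\tau$. Then:

(i) $\kappa(p,p)=\alpha/m_p$ for every atom.

(ii) $\kappa=0$ between distinct members of a home line, and between an anchor and the members of its home line.

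(iii) $\kappa\le8g$ between adjacent test atoms.

(iv) $\kappa\le-40g$ between all other pairs of distinct atoms.

Properties (i) and (ii) follow by direct calculation. For test atoms, (iii) and (iv) follow from (8).

Now let $(x,y)$ lie outside the home line of $b$. Then $y-b-a_*v(x)\in\mathcal Y\setminus\{0\}$, so $y$ agrees with $b$ at no more than $w-56g$ places of $T_*$. Each of the $w$ places of $\Omega\setminus T_*$ contributes at most $1/q$ to its inner product with the anchor. Thus $\kappa\le-52g$. Averaging over a home line gives $\kappa\le-52g+\alpha/s\le-40g$ for two anchors.

*Step 6. Prices.* For a nonempty set $A$ of atoms, of total mass $m(A)$, define

$$\Phi(A)=\frac1{m(A)}\sum_{p\ne p'\in A}m_pm_{p'}\kappa(p,p'),$$

where the sum is over ordered pairs. For any $Z\subset\Omega$ with $|Z|=w$, and $x\ne x'$, put

$$\kappa_Z(x,x')=w+\#\{P\in\Omega\setminus Z:x(P)=x'(P)\}+\langle\xi_x,\xi_{x'}\rangle-\tau\ \ge\ g.$$

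Since each evaluation on $\mathcal X$ is uniform, $\varphi=\sum_{x'\ne x}\kappa_Z(x,x')$ depends neither on $x$ nor on $Z$. On an admissible line, $\kappa=\kappa_T$. So such a line has $\Phi=\varphi$, and $g(s-1)\le\varphi\le8gs$.

Set $f=\alpha+\varphi$. Give each test atom the price $\alpha$ and each anchor the price $f/s$. By (i), a set $A$ containing $t$ anchors has gain $\alpha+t\varphi+\Phi(A)$. To obtain (6), we must show that

$$(9)\qquad\Phi(A)\le(1-t)\varphi.$$

Suppose first that $t=0$, and let $A$ maximize $\Phi$ among sets of test atoms. The maximum is positive. Each sum $\sum_{p'\in A\setminus\{p\}}\kappa(p,p')$ is then positive, since otherwise deleting $p$ would increase $\Phi$. By (iii) and (iv), each atom of $A$ has fewer than $|A|/6$ non-neighbors in $A$.

Take two adjacent atoms of $A$. Their common neighbors lie on their line, so this line contains more than $2|A|/3$ atoms of $A$. An atom off the line is adjacent to at most one of these, and would have more than $|A|/3$ non-neighbors. Hence $A\subset\Lambda(a,b)$ for some $a$ and $b$.

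If $|A|\le s/q$, then $\Phi(A)\le8gs/q\le\varphi$. Otherwise $A$ has two atoms for which $x-x'$ is a nonzero constant. In the notation of Step 4, $a=u_1/(x-x')$ is then a nonzero element of $\mathcal L(G)$. Its zeros in $\Omega$ lie in some set $Z$ of size $w$. Thus $\kappa\le\kappa_Z$ on pairs of distinct atoms of $A$. Since $\kappa_Z$ is positive, $\Phi(A)\le\varphi$.

Suppose next that $t=1$, and that $u$ test atoms of $A$ lie outside the anchor's home line. By (ii)–(iv) and the case $t=0$,

$$m(A)\Phi(A)\le u(\varphi+16gs-80gs)\le0.$$

Finally, suppose that $t\ge2$ and that $A$ has $u$ test atoms. Each lies outside the home lines of at least $t-1$ of the anchors, so

$$m(A)\Phi(A)\le u\varphi-80gs(t-1)u-40gs^2t(t-1)\le-(t-1)\varphi(u+ts).$$

This proves (9).

*Step 7. Tight codebooks.* Let $J=\lceil|\mathcal Y|/150\rceil$ and $K=|\mathcal Y|+J$. Select any $J$ disjoint admissible lines as clusters, and cluster every other test atom with its anchor. Each of these $K$ clusters has gain exactly $f$. By (7), their means form a tight codebook, and each atom is assigned to a nearest center.

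An atom on a selected line has loss $\alpha-f/s$, where $g\le f/s\le9g$. A test atom in a cluster consisting of an anchor and $u$ test atoms has loss $\alpha-\alpha/(s+u)$, and $\alpha/s=o(g)$.

By Lemma 6, with probability $1-o(1)$ we can select all $J$ lines among the atoms with $\sigma_p=1$. In particular, such tight codebooks exist, and on the exceptional event we use any one of them. Since $E\sum\sigma_p\alpha=0$,

$$E\min_{\beta\text{ tight}}\sum_p\sigma_ph_\beta(p)^2\le-\big(1/150-o(1)\big)gN.$$

Divide all squared lengths, the prices and $f$ by $2\nu$. The atoms are then in the unit ball, and the prices are at most 1. The total mass is $2N$, so Condition 1 holds with $c_0=1/(400\ell)$ for large $g$. The dimension is at most $q^2\nu+s+1$. Finally, $K\le2q^\nu$ and $N/K\ge s/2\ge\nu/(80q)$. $\square$

*Discussion.* The factor $\min(d,\log k)$ in (1) is the effective number of parameters per center. In low dimensions it is the number of coordinates. In high dimensions it is the cost of selecting one of polynomially many candidates, which is why Corollary 1 has the threshold found in [13].

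We have not optimized the constants, and the one in Theorem 4 is very small. For $d\ge\log k$ the rate is attained by empirical risk minimization. For smaller $d$ we used a covering constraint and a cubic penalty, and we do not claim that the unmodified procedure attains it.
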